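\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\KM}{\mathbf K^{M}}
\newcommand{\KMW}{\mathbf K^{MW}}
\newcommand{\GW}{\mathbf{GW}}
\newcommand{\bI}{\mathbf I}
\newcommand{\et}{\text{\'et}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Um}{Um}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Symp}{Sp}
\DeclareMathOperator{\KSp}{KSp}
\DeclareMathOperator{\CH}{CH}

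\title[Murthy's complete intersection conjecture]{Murthy's complete intersection conjecture:\\ counterexamples and the exact range of validity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Murthy's conjecture asserts that an ideal $I$ of height $n$ in $k[x_1,\dots,x_d]$ is generated by $n$ elements if $I/I^2$ is. We disprove it over every field and for every $n\ge3$, by explicit smooth irreducible subvarieties of $\A^{2n+1}$. Over an algebraically closed field of characteristic zero we show that the conjecture holds exactly when $n\le2$ or $d\le2n$. We also answer a question of Abhyankar: over any field, every affine space embedded as a closed subvariety of an affine space is a complete intersection.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a field, $A=k[x_1,\dots,x_d]$, and $I\subset A$ a proper ideal. Write $\mu$ for the minimal number of generators. One always has $\mu(I/I^2)\le\mu(I)\le\mu(I/I^2)+1$. The following conjecture comes from a question asked by Murthy in 1975 \cite{Mu}.

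\medskip
\noindent\textbf{Murthy's conjecture.} \emph{If $\operatorname{ht}I=\mu(I/I^2)=n$, then $\mu(I)=n$.}
\medskip

In other words, a local complete intersection in affine space with trivial normal bundle should be a complete intersection. A stronger form predicts $\mu(I)=\mu(I/I^2)$ for every $I$.

\subsection*{Previous results}
The case $n\le2$ is classical. Mohan Kumar \cite{MK78} proved in 1978 that
\begin{equation}\label{eq:MK}
\mu(I/I^2)\ge\dim A/I+2\quad\Longrightarrow\quad\mu(I)=\mu(I/I^2).
\end{equation}
This gives the conjecture for $d\le2n-2$. Mandal \cite{Ma84} extended \eqref{eq:MK} to ideals of $R[T]$ that contain a monic polynomial, and Das \cite{Das} improved the bound by one for $k=\overline{\F}_p$. Das, Tikader and Zinna \cite{DTZ} proved a monic inversion principle in Mohan Kumar's range, and observed that removing the restriction on the range would prove the conjecture.

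A proof of the conjecture in \cite{Fa} turned out to have a gap. It is known that a \emph{prescribed} set of generators of $I/I^2$ need not lift to generators of $I$; see \cite{Ma17}. Those examples do not contradict the conjecture, which has remained open.

A special case is a question of Abhyankar \cite[Question 2.2]{DG}: if $A/I$ is a polynomial ring in $m$ variables, is $I$ generated by $d-m$ elements? Over a general field this was known for $d-m\le2$ and for $d\ge2m+2$.

\subsection*{New results}

\begin{mainthm}\label{thm:A}
For every field $k$ and every $n\ge3$, there is a prime ideal $I$ of height $n$ in $A=k[x_1,\dots,x_{2n+1}]$ such that $A/I$ is smooth, $I/I^2$ is free of rank $n$, and $\mu(I)=n+1$.
\end{mainthm}

Here is the example for $n=3$. In $k[\tau,x_1,x_2,x_3,t_1,t_2,t_3]$ put
\begin{align*}
N&=(x_1^2+\tau x_3^2)^2-\tau(x_2^2-2x_1x_3)^2,\\
P&=(x_1^3-2\tau x_1x_3^2+4\tau x_2^2x_3)\,t_1-\tau x_2^3\,t_2+\tau^2x_3^3\,t_3.
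\end{align*}
Then
\[
I=(N^2t_1-x_1,\ N^2t_2-x_2,\ N^2t_3-x_3,\ NP-1)
\]
defines a smooth fourfold in $\A^7$ with trivial normal bundle, and $I$ is not generated by three elements.

The examples in Theorem~\ref{thm:A} have $\dim A/I=n+1$. Over $\C$ this is the smallest possible dimension, because we can improve \eqref{eq:MK} by two, for arbitrary ideals.

\begin{mainthm}\label{thm:B}
Let $k$ be algebraically closed and let $I$ be any proper ideal of $A=k[x_1,\dots,x_d]$. Then $\mu(I)=\mu(I/I^2)$ in each of the following cases:
\begin{enumerate}
\item $\mu(I/I^2)\ge\dim A/I+1$;
\item $\mu(I/I^2)\ge\dim A/I$ and $\operatorname{char}k=0$.
\end{enumerate}
\end{mainthm}

\begin{maincor}\label{cor:C}
Let $k$ be algebraically closed of characteristic zero. Murthy's conjecture holds for all ideals of height $n$ in $k[x_1,\dots,x_d]$ if and only if $n\le2$ or $d\le2n$. In particular, it holds in $d$ variables if and only if $d\le6$.
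\end{maincor}

Although the conjecture fails, Abhyankar's question has a positive answer.

\begin{mainthm}\label{thm:D}
Let $k$ be any field, and let $Z\subset\A^d_k$ be a closed subscheme that is a retract of $\A^d_k$. Then the ideal of $Z$ is generated by $d-\dim Z$ elements. In particular, the kernel of every surjective $k$-algebra homomorphism $k[x_1,\dots,x_d]\to k[y_1,\dots,y_m]$ is generated by $d-m$ elements.
\end{mainthm}

We also show that over $\mathbb Q$ and $\R$ the bound \eqref{eq:MK} cannot be improved, and neither can the bound in the main theorem of \cite{DTZ} (Proposition~\ref{prop:real} and Remark~\ref{rem:DTZ}).

Section~\ref{sec:counter} contains the counterexamples. It uses only classical tools and can be read on its own. Section~\ref{sec:obs} sets up an obstruction theory for generators of an ideal. This is an algebraic counterpart of the analytic theory of Forster and Ramspott \cite{FR}, built with the methods that Morel \cite{Mo} and Asok and Fasel \cite{AF15} developed for vector bundles. Sections~\ref{sec:retract} and~\ref{sec:closed} prove Theorems~\ref{thm:D} and~\ref{thm:B}.

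\subsection*{Conventions}
Vectors are columns, $e_1$ is the first basis vector, and $\Um_n(R)$ is the set of unimodular vectors in $R^n$. For $n\ge2$, a vector is \emph{completable} if it equals $\sigma e_1$ for some $\sigma\in\GL_n(R)$, or equivalently for some $\sigma\in\SL_n(R)$. We use two standard theorems throughout.
\begin{itemize}
\item[(QS)] Finitely generated projective modules over a polynomial ring over a field are free \cite{Qu,Su76}. In particular, unimodular vectors over such a ring are completable.
\item[(L)] If $R$ is smooth over a field and $u(T)\in\Um_n(R[T])$, then $u(T)=\varepsilon(T)u(0)$ for some $\varepsilon(T)\in\GL_n(R[T])$ with $\varepsilon(0)=1$.
\end{itemize}
Statement (L) holds because the projective module $R[T]^n/R[T]u(T)$ is extended from $R$, by Lindel's theorem \cite{Li}.

\section{Counterexamples}\label{sec:counter}

The following construction turns a non-completable vector into an ideal that needs an extra generator.

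\begin{proposition}\label{prop:graph}
Let $B$ be a polynomial ring over a field, let $n\ge 2$, and let $u,v\in B^n$ with $g=\sum u_iv_i\ne0$. In $A=B[t_1,\dots,t_n]$ put
\[
I=\Bigl(g^2t_1-u_1,\ \dots,\ g^2t_n-u_n,\ g\sum v_it_i-1\Bigr).
\]
Then $A/I\cong B_g$, and $I/I^2$ is free of rank $n$. If $I$ is generated by $n$ elements, then $u$ is completable over $B_g$.
\end{proposition}

\begin{proof}
Put $f=g^2t-u\in A^n$. The last generator of $I$ shows that $g$ is invertible modulo $I$. In $A_g$, that generator lies in $(f_1,\dots,f_n)$, and $A_g$ is the polynomial ring $B_g[f_1,\dots,f_n]$. Hence $A/I\cong B_g$ via $t\mapsto u/g^2$, and $f$ is a basis of $I/I^2$.

Suppose that the entries of $F\in A^n$ generate $I$. Consider the $B$-algebra homomorphism
\[
\rho\colon A\to B_g[T],\qquad t\mapsto Tu/g^2 .
\]
It sends $f$ to $(T-1)u$ and the last generator of $I$ to $T-1$. So $\rho(I)$ generates the ideal $(T-1)$. It follows that
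\[
\rho(F)=(T-1)\,G(T)\quad\text{with}\quad G(T)\in\Um_n(B_g[T]).
\]

At $T=0$ we have $G(0)=-F|_{t=0}\in B^n$. This vector is unimodular over $B$ itself, because the last generator of $I$ becomes $-1$ at $t=0$. By (QS) it is completable.

To compute $G(1)$, write $F\equiv\sigma f$ modulo $I^2$, where $\sigma\in\GL_n(A/I)=\GL_n(B_g)$. Apply $\rho$, divide by $T-1$, and set $T=1$. This gives $G(1)=\sigma u$.

By (L), $G(1)$ is completable because $G(0)$ is. Hence $u$ is completable.
\end{proof}

This already disproves the conjecture. Take $B=k[u_1,\dots,u_n,v_1,\dots,v_n]$ with $n\ge3$. Then $u\in\Um_n(B_g)$ specializes to every unimodular vector of length $n$ over a $k$-algebra, and not all of those are completable.

To reach the optimal dimension we need a smaller example. Mohan Kumar \cite{MK85} constructed one when $n-1$ is prime. The next lemma adapts his patching argument to all $n\ge3$, using congruences of Schwarzenberger type for Chern classes.

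\begin{lemma}\label{lem:norm}
Let $n\ge3$ and let $p$ be a prime dividing $n-1$. Let $L=K(\theta)$ be a field extension of degree $p^r\ge n$, and put
\[
N=\operatorname{Norm}_{L/K}(x_1+x_2\theta+\dots+x_n\theta^{n-1})\in K[x_1,\dots,x_n].
\]
Then $x=(x_1,\dots,x_n)$ is not completable over $K[x_1,\dots,x_n]_N$.
\end{lemma}

\begin{proof}
Work in $\PP^n_K$, with coordinates $x_0,\dots,x_n$ and hyperplane class $h$. Let $H=V_+(N)$ and $H_\infty=V_+(N,x_0)$.

If $K'/K$ is finite of degree prime to $p$, then $L\otimes_KK'$ is a field, so $N$ has no nontrivial zero over $K'$. Thus every closed point of $H_\infty$ has degree divisible by $p$, and therefore so does every subvariety of $H_\infty$. Intersecting with $x_0=0$, we see that the same holds for every subvariety of $H$ of positive dimension. Put $\Omega=\PP^n\setminus H_\infty$. The localization sequence gives
\begin{equation}\label{eq:chow}
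\CH^*(\Omega)/p=\F_p[h]/(h^{n+1}),\qquad h^i\ne0\ \text{ in }\CH^i(D_+(N))/p\ \text{ for }i<n.
\end{equation}

Suppose that $x=\sigma e_1$ for an invertible matrix $\sigma$ on $D_+(x_0)\cap D_+(N)$. Use $\sigma$ to glue trivial bundles of rank $n$ on $D_+(x_0)$ and $D_+(N)$ into a bundle $E$ on their union $\Omega$. The sections $x$ and $e_1$ glue to a section of $E$ whose zero scheme is the reduced origin of $D_+(x_0)=\A^n$. So $c_n(E)=h^n$. Since $E$ is trivial on $D_+(N)$, \eqref{eq:chow} shows that $c_i(E)\equiv0\pmod p$ for $0<i<n$.

The map $K_0(\PP^n)\to K_0(\Omega)$ is onto, so $[E]=\sum_am_a[\mathcal O(a)]$ for some integers $m_a$. Thus
\[
\prod_a(1+ah)^{m_a}=1+h^n\quad\text{in }\F_p[h]/(h^{n+1}).
\]
Put $s_j=\sum_am_aa^j\in\F_p$. Taking logarithmic derivatives gives
\[
\sum_{j=1}^n(-1)^{j-1}s_jh^{j-1}\equiv nh^{n-1}\pmod{h^n}.
\]
Hence $s_j=0$ for $1\le j<n$, and $s_n=\pm n\ne0$. But $1\le n-(p-1)<n$, and $s_n=s_{n-(p-1)}$ by Fermat's little theorem. This is a contradiction.
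\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Choose a prime $p$ dividing $n-1$ and an integer $r$ with $p^r\ge n$. Apply Lemma~\ref{lem:norm} with $K=k(\tau)$ and $\theta^{p^r}=\tau$. Then $N$ lies in $B=k[\tau,x_1,\dots,x_n]$. It is homogeneous of positive degree in the $x_i$, so $N=\sum x_iv_i$ with $v_i\in B$. The vector $x$ is not completable over $B_N$, since it is not completable over the localization $K[x_1,\dots,x_n]_N$. Now apply Proposition~\ref{prop:graph} with $u=x$ and $g=N$. The example in the introduction is the case $n=3$, $p^r=4$.
\end{proof}

Over real fields the conjecture fails as soon as one leaves the range \eqref{eq:MK}. The first example is the disjoint union of a sphere and a plane in $\A^5$.

\begin{proposition}\label{prop:real}
Let $k\subset\R$, let $n\ge3$ with $n\ne4,8$, and put $q=x_1^2+\dots+x_n^2$. In $A=k[x_1,\dots,x_n,t_1,\dots,t_{n-1}]$ let
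\[
I=(q-1,t_1,\dots,t_{n-1})\cap(x_1,\dots,x_n).
\]
Then $I$ has height $n$, $\dim A/I=n-1$, and $I/I^2$ is free of rank $n$, but $\mu(I)=n+1$.
\end{proposition}

\begin{proof}
Call the two ideals $I_1$ and $I_2$. They are comaximal complete intersections of height $n$. So $I=I_1I_2$, and only the last assertion needs proof.

Suppose that $F\in A^n$ generates $I$. Setting $t=0$ gives $F|_{t=0}=(q-1)G$, where the entries of $G$ generate the ideal $(x_1,\dots,x_n)$ of $k[x_1,\dots,x_n]$. Thus $G\colon\R^n\to\R^n$ vanishes only at the origin, and its Jacobian there is invertible. So $\gamma=G/|G|\colon S^{n-1}\to S^{n-1}$ has degree $\pm1$.

The vector $F$ is a basis of $I_1/I_1^2$. So $F\equiv\sigma\cdot(q-1,t_1,\dots,t_{n-1})$ modulo $I_1^2$, with $\sigma\in\GL_n(A/I_1)$. Hence $G=\sigma e_1$ on the sphere, and $\gamma^*TS^{n-1}$ is trivial. As $\gamma$ is a homotopy equivalence, $S^{n-1}$ is parallelizable. This forces $n\in\{1,2,4,8\}$ \cite{BM}.
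\end{proof}

\begin{remark}\label{rem:DTZ}
The main question of \cite{DTZ} asks whether $n$ generators of $I/I^2$, for $I\subset R[T]$ of height $n$, lift to generators of $I$ whenever they do so after all monic polynomials are inverted. It is proved there for regular domains $R$, essentially of finite type over an infinite perfect field of characteristic not $2$, when $2n\ge\dim R+3$. In Proposition~\ref{prop:real} write $A=R[T]$ with $T=x_1$. Then $I$ contains the monic polynomial $x_1(q-1)$, so the hypothesis holds trivially. The conclusion fails, and $2n=\dim R+2$.
\end{remark}

For completeness we recall the classical case.

\begin{lemma}\label{lem:small}
Let $I$ be a proper ideal of a polynomial ring $A$ over a field. If $n=\mu(I/I^2)\le2$, then $\mu(I)=n$.
\end{lemma}

\begin{proof}
By Nakayama's lemma there are $z\in I$ and $f\in I^n$ such that $f$ generates $I$ on $D(1-z)$. If $n\le1$, then $I$ is locally principal, hence principal. If $n=2$, then $f$ is completable on $D(z(1-z))$, like every unimodular vector of length two. So the generating vectors $f$ on $D(1-z)$ and $e_1$ on $D(z)$ glue to a surjection onto $I$ from a projective module of rank two. This module is free by (QS).
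\end{proof}

\section{Obstructions to generating an ideal}\label{sec:obs}

\subsection{Background}
In this section the base field $k$ is perfect and $n\ge3$. Cohomology is Nisnevich cohomology, and $M$ denotes a strictly $\A^1$-invariant sheaf of abelian groups on smooth $k$-schemes. Put $S=\A^n\setminus0$. We use the following facts. The first two are due to Morel \cite{Mo}; see also \cite{AF15}, and \cite{HK} for finite fields.

\begin{itemize}
\item[(M1)] The sheaves $M$ form an abelian category, on which the contraction $M\mapsto M_{-1}$ is exact. On a smooth scheme, the Zariski and Nisnevich cohomology of $M$ agree and are computed, also with supports, by the Gersten complex. Its term of degree $q$ is a sum, over the points $y$ of codimension $q$, of groups isomorphic to $M_{-q}(k(y))$. Moreover, $(\KMW_r)_{-1}=\KMW_{r-1}$ and $\operatorname{Hom}(\KMW_n,M)=M_{-n}(k)$.

\item[(M2)] The space $S$ is $\A^1$-$(n-2)$-connected. The sheaves $\pi_q=\pi_q^{\A^1}(S)$ are strictly $\A^1$-invariant, and $\pi_{n-1}=\KMW_n$. In the Postnikov tower $(S_q)$ of $S$, the space $S_q$ is the homotopy fibre of a map $S_{q-1}\to K(\pi_q,q+1)$. For $Y$ smooth and $q>\dim Y$, one has $[Y,S]_{\A^1}=[Y,S_q]_{\A^1}$.

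\item[(M3)] If $Y=\Spec R$ is smooth, then $[Y,S]_{\A^1}$ is the quotient of $\Um_n(R)$ by the equivalence relation generated by $u(0)\sim u(1)$ for $u(T)\in\Um_n(R[T])$ \cite[\S4.2]{AHW}.
\end{itemize}

For a morphism $u\colon Y\to S$, write $[u]\in H^{n-1}(Y,\KMW_n)$ for the pullback of the fundamental class $S\to S_{n-1}=K(\KMW_n,n-1)$. This notation also makes sense for $n=2$, since $\pi_1^{\A^1}(\A^2\setminus0)=\KMW_2$.

\begin{lemma}\label{lem:add}
For $Y$ smooth, $u\colon Y\to S$ and $\sigma\colon Y\to\SL_n$, one has $[\sigma u]=[\sigma e_1]+[u]$.
\end{lemma}

\begin{proof}
It suffices to treat the universal case $Y=\SL_n\times S$. The localization sequence for $\SL_n\times0\subset\SL_n\times\A^n$ is split by $e_1$. It gives
\[
H^{n-1}(\SL_n\times S,\KMW_n)=H^{n-1}(\SL_n,\KMW_n)\oplus H^0(\SL_n,\KMW_0).
\]
The last summand is $\KMW_0(k)$, because $\SL_n$ is $\A^1$-connected. So a class is determined by its restrictions to $\SL_n\times\{e_1\}$ and $\{1\}\times S$. On both, the formula is clear.
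\end{proof}

\subsection{The obstructions}
Let $X=\Spec A$ be a smooth integral affine $k$-scheme, $I\subset A$ a proper ideal, and $Z=V(I)$. We make no assumption on the singularities of $Z$. A \emph{neighbourhood} is an open set $V=D(g)$ with $g\in1+I$. Every closed subset of $X$ disjoint from $Z$ misses some neighbourhood. The limit of all neighbourhoods is
\[
X_0=\Spec A_0,\qquad A_0=(1+I)^{-1}A,
\]
and $IA_0$ lies in the Jacobson radical of $A_0$. Put
\[
H^q(X_0,M)=\varinjlim_VH^q(V,M),\qquad H^q_\Phi(M)=\varinjlim_VH^q_{X\setminus V}(X,M).
\]
Thus $H^q_\Phi$ is cohomology with supports disjoint from $Z$. There is an exact sequence
\begin{equation}\label{eq:les}
H^q(X,M)\to H^q(X_0,M)\xrightarrow{\ \delta\ }H^{q+1}_\Phi(M)\to H^{q+1}(X,M)\to H^{q+1}(X_0,M).
\end{equation}

Suppose that $I/I^2$ is generated by $n$ elements. By Nakayama's lemma, some $f\in A_0^n$ generates $IA_0$. On a small neighbourhood $V$, it defines a morphism $f\colon V\setminus Z\to S$. Put $U=X\setminus Z$. Let
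\[
o(f)\in H^n_\Phi(\KMW_n)
\]
be the class of the image of $[f]$ under the boundary map
\[
H^{n-1}(V\setminus Z,\KMW_n)\to H^n_{X\setminus V}(U,\KMW_n)=H^n_{X\setminus V}(X,\KMW_n).
\]
The equality here is excision. By Lemma~\ref{lem:add},
\begin{equation}\label{eq:change}
o(\sigma f)=o(f)+\delta[\sigma e_1]\qquad\text{for }\sigma\in\SL_n(A_0).
\end{equation}

\begin{proposition}\label{prop:obs}
Suppose that $o(f)=0$ and that $H^{q+1}_\Phi(\pi_q)=0$ for all $q\ge n$. Then $I$ is generated by $n$ elements.
\end{proposition}

\begin{proof}
We first show that, after shrinking $V$, the homotopy class of $f\colon V\setminus Z\to S$ extends to $U$. Suppose we have a map $U\to S_{q-1}$, together with a homotopy from its restriction to $V\setminus Z$ to the map induced by $f$. Such data exist for $q=n-1$, since $S_{n-2}$ is contractible. By (M2), the obstruction to lifting them to $S_q$ lies in the relative group
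\[
H^{q+1}(U,V\setminus Z;\pi_q)=H^{q+1}_{X\setminus V}(X,\pi_q),
\]
and it is natural in $V$. For $q=n-1$ it represents $\pm o(f)$. So by hypothesis each obstruction vanishes after shrinking $V$. After finitely many steps we reach $q>\dim X$, and (M2) gives the extension.

Now we use Quillen's patching argument \cite{Qu}. Write $V=D(g)$ and $z=1-g\in I$. If $z=0$, then $f$ already generates $I$, so assume $z\ne0$. The affine scheme $D(z)$ lies in $U$. By (M3), the restriction of the extension to $D(z)$ is represented by some $u\in\Um_n(A_z)$. By (M3) and (L), applied on $D(gz)$, we have
\[
f=\varepsilon(1)u\quad\text{for some }\varepsilon(T)\in\GL_n(A_{gz}[T])\text{ with }\varepsilon(0)=1.
\]
The entries of $\varepsilon(T)^{\pm1}-1$ are divisible by $T$, and those of $(\varepsilon(1)\varepsilon(T)^{-1})^{\pm1}-1$ are divisible by $1-T$. Take $e$ large, and choose $c\in g^eA$ with $1-c\in z^eA$. Substituting $T=c$ clears the relevant denominators, so
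\[
\beta=\varepsilon(c)\in\GL_n(A_z),\qquad\alpha=\varepsilon(1)\varepsilon(c)^{-1}\in\GL_n(A_g).
\]
The vector $F=\alpha^{-1}f=\beta u$ has entries in $A_g\cap A_z=A$. It generates $I$ on $D(g)$ and the unit ideal on $D(z)$. Hence it generates $I$.
\end{proof}

\section{Retracts of affine space}\label{sec:retract}

The main step is a rigidity property of cohomology in positive degrees. In the next lemma, $R$ is a smooth domain over a perfect field, $A=R[x_1,\dots,x_d]$ and $X=\A^d_R$. We keep the notation of Section~\ref{sec:obs}. An $R$-morphism $\varphi\colon X_0\to D(g)$ is a vector $\varphi\in A_0^d$ such that $g(\varphi)$ is a unit. This condition depends only on $\varphi$ modulo $IA_0$.

\begin{lemma}\label{lem:rigid}
Let $V=D(g)$ and $\alpha\in H^q(V,M)$ with $q\ge1$. If two $R$-morphisms $\varphi,\psi\colon X_0\to V$ agree modulo $IA_0$, then $\varphi^*\alpha=\psi^*\alpha$ in $H^q(X_0,M)$.
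\end{lemma}

\begin{proof}
\emph{Step 1.} Suppose that $a\in A$, that $\alpha$ vanishes on $V\cap D(a)$, and that
\[
\psi=\varphi+b^2c,\qquad\text{where }b=a(\varphi)\text{ and }c\in(IA_0)^d.
\]
Lift $\alpha$ to a class $\tilde\alpha$ on $V$ with support in $\{a=0\}$. Choose a neighbourhood $W$ on which $\varphi$ and $c$ are defined, and put $\varphi_T=\varphi+Tb^2c$. Taylor expansion gives
\[
a(\varphi_T)=b\,(1+Tbe),\qquad g(\varphi_T)=g(\varphi)+Tb^2e',
\]
with $e,e'\in I\mathcal O(W)[T]$. Let $\Omega\subset W\times\A^1$ be the open set on which $g(\varphi_T)$ and $1+Tbe$ are both invertible. After shrinking $W$, it contains $W\times\{0,1\}$. It then also contains $D=\{b=0\}\times\A^1$.

The morphism $\varphi_T\colon\Omega\to V$ pulls $\{a=0\}$ back to $D$. By excision,
\[
\varphi_T^*\tilde\alpha\in H^q_D(\Omega,M)=H^q_D(W\times\A^1,M).
\]
Forgetting supports, we get a class on $W\times\A^1$ whose restrictions at $T=0$ and $T=1$ are $\varphi^*\alpha$ and $\psi^*\alpha$. These are equal by homotopy invariance.

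\emph{Step 2.} We join arbitrary $\varphi$ and $\psi$ by finitely many moves of this kind. Since $q\ge1$, the class $\alpha$ is Zariski locally zero, by (M1). Choose $a_1,\dots,a_r\in A$ that generate the unit ideal of $A_g$, such that $\alpha$ vanishes on each $V\cap D(a_j)$. Put
\[
J_j=\bigl(a_j(\psi)^2,\dots,a_r(\psi)^2\bigr)\subset A_0 ,
\]
so that $J_1=A_0$ and $J_{r+1}=0$. We construct $\varphi_1=\varphi,\varphi_2,\dots,\varphi_{r+1}$ with
\[
\varphi_j\equiv\psi\pmod{IJ_j}\qquad\text{and}\qquad\varphi_j^*\alpha=\varphi^*\alpha.
\]
Given $\varphi_j$, put $b=a_j(\varphi_j)$. Then $b^2\equiv a_j(\psi)^2$ modulo $IJ_j$, so $J_j=(b^2)+J_{j+1}+IJ_j$. By Nakayama's lemma, $J_j=(b^2)+J_{j+1}$. Therefore $\psi-\varphi_j\equiv b^2c$ modulo $IJ_{j+1}$, for some $c\in(IA_0)^d$. Put $\varphi_{j+1}=\varphi_j+b^2c$. Step~1 gives $\varphi_{j+1}^*\alpha=\varphi_j^*\alpha$. Finally, $\varphi_{r+1}=\psi$ because $J_{r+1}=0$.
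\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
A surjection onto a polynomial algebra has a section, so the second assertion follows from the first.

Let $r\colon\A^d_k\to Z$ be a retraction. As a retract of affine space, $Z$ is integral and smooth. Every vector bundle $E$ on $Z$ is trivial, because $E=(r^*E)|_Z$ and (QS) applies. So the conormal module of $Z$ is free of rank $n=d-\dim Z$. By Lemma~\ref{lem:small} we may assume $n\ge3$.

The subscheme $Z$, the retraction, and $n$ generators of the conormal module are all defined over a subring $R\subset k$ that is smooth over the prime field. It suffices to show that the ideal $I$ of the resulting retract $Z\subset X=\A^d_R$ is generated by $n$ elements. We apply Section~\ref{sec:obs} over the prime field.

We claim that $H^q(X,M)\to H^q(X_0,M)$ is bijective for all $M$ and all $q\ge1$. It is injective because $H^q(X,M)=H^q(\Spec R,M)$ and $X_0$ has the $R$-point $r(0)$. For surjectivity, let $\alpha\in H^q(V,M)$ for a neighbourhood $V$. The inclusion $X_0\to V$ and the map $r\colon X_0\to Z\subset V$ agree modulo $IA_0$. By Lemma~\ref{lem:rigid}, $\alpha$ agrees on $X_0$ with $r^*\alpha$, which is defined on all of $X$. This proves the claim.

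By \eqref{eq:les}, $H^{q+1}_\Phi(M)=0$ for all $q\ge1$. So all the obstructions in Proposition~\ref{prop:obs} vanish.
\end{proof}

\section{Algebraically closed fields}\label{sec:closed}

In this section $k$ is algebraically closed, $X=\A^d_k$, and $Z=V(I)$ is any nonempty closed subscheme. Since $H^q(X,M)=0$ for $q\ge1$, the sequence \eqref{eq:les} gives
\begin{equation}\label{eq:delta}
\delta\colon H^q(X_0,M)\xrightarrow{\ \sim\ }H^{q+1}_\Phi(M)\qquad(q\ge1).
\end{equation}
We show that the higher obstruction groups vanish, and then use \eqref{eq:change} to remove $o(f)$.

\subsection{The higher obstructions}

\begin{lemma}\label{lem:cd}
One has $H^q(X_0,M)=0$ for all $q>\dim Z$.
\end{lemma}

\begin{proof}
We use the effacement argument of Quillen and Gabber; compare \cite{CHK}. By \eqref{eq:delta} and (M1), it suffices to show that a class $\beta\in H^{q+1}_C(X,M)$ vanishes in $H^{q+1}_\Phi(M)$, where $C$ is closed of codimension $q+1$ and disjoint from $Z$.

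The directions of the lines joining a point of $C$ to a point of $Z$ form a subset of $\PP^{d-1}$ of dimension at most $\dim C+\dim Z\le d-2$. Projecting along a general direction, we may therefore write $X=Y\times\A^1$ so that $C$ is finite over $Y$ and its image $D\subset Y$ is disjoint from the image of $Z$.

Now $C$ is closed in $Y\times\PP^1$, so $\beta$ defines a class in $H^{q+1}_{D\times\PP^1}(Y\times\PP^1,M)$. Its restriction along the section at $\infty$ is zero. By homotopy invariance on the chart $\PP^1\setminus0$, its restriction along the section at $1$ is zero. By homotopy invariance on the chart $\A^1$, the image of $\beta$ in $H^{q+1}_{D\times\A^1}(X,M)$ is zero. Since $D\times\A^1$ is disjoint from $Z$, this proves the lemma.
\end{proof}

\begin{lemma}\label{lem:top}
Let $k=\C$ and $\dim Z\le n$. Then $H^n(X_0,\KM_r/\ell)=0$ for all $r\ge0$ and $\ell\ge1$.
\end{lemma}

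\begin{proof}
We use Rost's cycle complexes \cite{Ro} for Milnor $K$-theory modulo $\ell$. Represent a class on a neighbourhood $V$ by a cycle $\alpha$ of codimension $n$, and regard $\alpha$ as a chain on $X$. Then $\beta=\partial\alpha$ is a cycle whose support $C\subset X\setminus V$ has pure codimension $n+1$. Every cycle of codimension $n$ on $X$ is a boundary, so we may assume $\beta\ne0$. Give $C$ its reduced structure. For $v,w\in\C^d$ define
\[
p\colon C\times\A^1\to X,\qquad p(c,s)=c+sv+s^2w.
\]

\emph{Claim.} For general $(v,w)$, the map $p$ is finite, the set $p^{-1}(Z)$ is finite and avoids $s=0$, and $p$ is a closed immersion over some neighbourhood of $Z$.

If $w\ne0$ and the direction of $w$ is not a point at infinity of $C$, then $p$ is proper, hence finite. The set $p^{-1}(Z)$ avoids $s=0$ because $C\cap Z=\emptyset$. For the rest we count dimensions.
\begin{itemize}
\item The triples $(c,s,z)\in C\times\mathbb G_m\times Z$ form a variety of dimension at most $d$. For each triple, $p(c,s)=z$ imposes $d$ independent affine-linear conditions on $(v,w)$. So for general $(v,w)$ the set $p^{-1}(Z)$ is finite and lies over the smooth locus of $C$.
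\item At such a point, $p$ is ramified only if $v+2sw\in T_cC$. The vectors $sv+s^2w$ and $v+2sw$ can be prescribed independently, so this imposes $n+1$ further conditions. It does not occur for general $(v,w)$.
\item If two distinct points $(c,s)$ and $(c',s')$ map to the same $z\in Z$, then $s$ and $s'$ are distinct and nonzero. This imposes $2d$ independent conditions on $(v,w)$. The tuples $(c,s,c',s',z)$ vary in dimension at most $2d-n<2d$, so this does not occur either.
\end{itemize}
Thus the fibre of $p$ over each closed point of $Z$ is empty or a single reduced point. The claim follows from Nakayama's lemma.

Let $\tilde\beta$ be the pullback of $\beta$ to $C\times\A^1$; it is a cycle. The chain $\{s\}\cdot\tilde\beta$ has boundary $\pm\beta$, placed on $C\times0$. So, for a suitable sign, $\alpha\pm p_*(\{s\}\cdot\tilde\beta)$ is a cycle on $X$, hence a boundary. It remains to show that $p_*(\{s\}\cdot\tilde\beta)$ is a boundary on some neighbourhood.

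Shrink $V$ so that $p$ identifies $E=p^{-1}(V)$ with a closed subscheme of $V$ and $s$ is a unit on $E$. The ring $\mathcal O(E)/I\mathcal O(E)$ is a finite-dimensional $\C$-algebra, so $s$ has an $\ell$-th root in it. Lift this root to $y\in\mathcal O(E)$. After shrinking $V$, the function $y$ is a unit, and $s/y^\ell\in1+I\mathcal O(E)$. Lift $s/y^\ell$ to $e\in1+I\mathcal O(V)$, and shrink $V$ so that $e$ is a unit. We work modulo $\ell$, so on $V$ we have
\[
p_*(\{s\}\cdot\tilde\beta)=\{e\}\cdot p_*\tilde\beta .
\]
The cycle $p_*\tilde\beta$ is defined on all of $X$, so it is a boundary. Its product with the symbol of the unit $e$ is therefore a boundary on $V$.
\end{proof}

We need the known structure of $\pi_n=\pi_n^{\A^1}(\A^n\setminus0)$ in characteristic zero. There is an exact sequence of strictly $\A^1$-invariant sheaves
\begin{equation}\label{eq:pin}
\mathbf T\longrightarrow\pi_n\longrightarrow\GW^n_{n+1},
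\end{equation}
whose second map is onto after $n$ contractions. For $n\ge4$ one has $\mathbf T=\KM_{n+2}/24$. This is due to Asok, Bachmann and Hopkins \cite[\S7]{ABH}; see also \cite{AF17} for the surjectivity. For $n=3$ the sequence is given by \cite[Theorem 3]{AF15}. In that case $\mathbf T$ is the sheaf $\mathbf T_5$ of \cite{AF14}, an extension of a quotient of $\KM_5/24$ by $\bI^6$. Here $\bI^r$ is the $r$-th power of the fundamental ideal in the Witt sheaf. Finally, $(\GW^n_{n+1})_{-n}=\GW^0_1$, compatibly with the action of the forms $\langle a\rangle$ \cite[\S3]{AF15}.

\begin{proposition}\label{prop:pin}
If $k=\C$ and $\dim Z\le n$, then $H^n(X_0,\pi_n)=0$.
\end{proposition}

\begin{proof}
Let $\mathcal C$ be the class of sheaves $M$ with $H^n(X_0,M)=0$. It is closed under extensions. It is closed under quotients, because $H^{n+1}(X_0,-)=0$ by Lemma~\ref{lem:cd}. It contains:
\begin{itemize}
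\item every $M$ with $M_{-n}=0$, by (M1);
\item every $\KM_r/\ell$, by Lemma~\ref{lem:top};
\item every $\bI^r$, since $\bI^j/\bI^{j+1}\cong\KM_j/2$ \cite{OVV} and $\bI^j$ vanishes on smooth complex $d$-folds for $j>d$;
\item the sheaf $\KM_n$, since $\CH^n(V)=0$ for every open $V\subset\A^d$;
\item the sheaf $\KMW_n$, which is an extension of $\KM_n$ by $\bI^{n+1}$.
\end{itemize}
In particular $\mathbf T\in\mathcal C$. By \eqref{eq:pin}, it remains to treat the image $M$ of $\pi_n\to\GW^n_{n+1}$. We have $M_{-n}=\GW^0_1$.

For a field $F\supset\C$, the group $GW^0_1(F)$ is the abelianization of the stable orthogonal group. By the Cartan--Dieudonn\'e theorem it is generated by reflections. The reflection in a vector of norm $a$ has class $\langle a\rangle\epsilon$, where $\epsilon\in GW^0_1(\C)$ is the class of the automorphism $-1$ of $\langle1\rangle$. By (M1), $\epsilon$ defines a morphism $\KMW_n\to M$. We have just seen that this morphism is onto after $n$ contractions. So its image and its cokernel both lie in $\mathcal C$, and hence $M\in\mathcal C$.
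\end{proof}

\subsection{The first obstruction}
Put $G=H^{n-1}(X_0,\KMW_n)$.

\begin{lemma}\label{lem:rep}
If $\dim Z\le n$, then every element of $G$ has the form $[u]$ with $u\in\Um_n(A_0)$.
\end{lemma}

\begin{proof}
An element of $G$ is represented by a map $V\to S_{n-1}$. The finitely many obstructions to lifting it to $S$ lie in the groups $H^{q+1}(V,\pi_q)$ with $q\ge n$. By Lemma~\ref{lem:cd}, each vanishes after shrinking $V$. Now apply (M3).
\end{proof}

To make $u$ completable, we follow the strategy of Fasel, Rao and Swan \cite{FRS}: cut down to low dimension, prove a divisibility statement, and apply Suslin's factorial theorem. We cut down to a surface, on which arbitrary singularities can be allowed. Write $\KSp_1(B)$ for the abelianization of the stable symplectic group of a ring $B$.

\begin{lemma}\label{lem:KSp}
If $B$ is a finitely generated $\C$-algebra of dimension at most $2$, then $\KSp_1(B)$ is divisible.
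\end{lemma}

\begin{proof}
The residue fields of $B$ have cohomological dimension at most $2$. By the Quillen--Lichtenbaum theorem, $K_1(B;\Z/\ell)$ therefore agrees with its \'etale version for every prime $\ell$ \cite{RO,CM}. By the Hermitian analogue \cite[Theorem 2.7]{BKSO}, the same holds for $\KSp_1(B;\Z/2)$. Neither theorem requires regularity.

In the \'etale descent spectral sequence, the terms contributing to degree one are $H^p_{\et}(B,\mathcal F_{p+1})$, where $\mathcal F_j$ is the $j$-th homotopy sheaf with finite coefficients. By Artin's vanishing theorem, only $p\le2$ can contribute. By the rigidity theorems of Gabber, Suslin and Karoubi (see \cite{BKSO}), the stalks of $\mathcal F_j$ for $j\ge1$ are $\pi_j(BU;\Z/\ell)$ in the first case and $\pi_j(B\Symp;\Z/2)$ in the second.

Since $\pi_j(B\Symp;\Z/2)=0$ for $j=1,2,3$, we get $\KSp_1(B;\Z/2)=0$. So $\KSp_1(B)$ is $2$-divisible.

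For $K$-theory the only contributing term is $H^1_{\et}(B,\mu_\ell)$. So the natural edge map $K_1(B)/\ell\to H^1_{\et}(B,\mu_\ell)$ is injective. This map kills $SK_1(B)$, because every element of $SK_1(B)$ is pulled back from some variety $\SL_r$, and $H^1_{\et}(\SL_r,\mu_\ell)=0$. As $SK_1(B)$ is a direct summand of $K_1(B)$, it follows that $SK_1(B)/\ell=0$. Thus $SK_1(B)$ is divisible.

The composite of the forgetful and hyperbolic maps
\[
\KSp_1(B)\to SK_1(B)\to\KSp_1(B)
\]
is multiplication by $\langle1,-1\rangle=2\in GW(\C)$, so it is surjective. Hence $\KSp_1(B)$ is a quotient of a divisible group.
\end{proof}

\begin{proposition}\label{prop:first}
Suppose that $\dim Z\le n-1$, or that $k=\C$ and $\dim Z\le n$. Then every element of $G$ has the form $[\sigma e_1]$ with $\sigma\in\SL_n(A_0)$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:rep}, the given element is $[u]$ for some $u\colon V\to S$.

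Suppose first that $\dim Z\le n-1$. Then $u$ is completable over $A/I$, by Suslin's cancellation theorem for affine algebras over algebraically closed fields \cite{Su77b}. Lift the other columns of a completion to $A_0$. The resulting matrix is invertible, since $IA_0$ lies in the Jacobson radical. So $u$ is completable over $A_0$.

Now let $k=\C$ and $\dim Z\le n$. We first show that $G$ is divisible. Multiplying $u$ by an element of $\SL_n(\C)$ does not change $[u]$. By Kleiman's transversality theorem, we may therefore assume that $u$ is transverse to
\[
S'=\{x_3=\dots=x_n=0\}\cong\A^2\setminus0,
\]
and that $Y=u^{-1}(S')$ meets $Z$ in dimension at most $2$. The normal bundle of $S'$ in $S$ is trivialized by $x_3,\dots,x_n$. The resulting Gysin map $H^1(S',\KMW_2)\to H^{n-1}(S,\KMW_n)$ is an isomorphism, since the boundary maps at the origin identify both groups compatibly with $GW(\C)=\Z$. By transverse base change, $[u]$ is, up to sign, the image of $[(u_1,u_2)]$ under the Gysin map
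\[
i_*\colon H^1(Y_0,\KMW_2)\to G,\qquad Y_0=Y\times_VX_0=\Spec R_0 .
\]

The groups $\Symp_{2r}$ are $\A^1$-connected. The fibre sequences $\Symp_{2r-2}\to\Symp_{2r}\to\A^{2r}\setminus0$ show that
\[
\pi_1^{\A^1}(\Symp_{2r})=\pi_1^{\A^1}(\SL_2)=\KMW_2.
\]
So there are compatible classes $\kappa_r\in H^1(\Symp_{2r},\KMW_2)$, with $\kappa_1$ the class of the first column. For a pointed $\A^1$-connected space, $H^1(-,M)=\operatorname{Hom}(\pi_1^{\A^1}(-),M)$. It follows that the pullback of $\kappa_r$ under the group law is the sum of its pullbacks under the two projections. The classes $\kappa_r$ therefore define a homomorphism
\[
\kappa\colon\KSp_1(R_0)\to H^1(Y_0,\KMW_2).
\]
The vector $(u_1,u_2)$ is the first column of a matrix in $\SL_2(R_0)=\Symp_2(R_0)$. Hence $[u]$ lies in the image of $i_*\kappa$.

Put $B=R_0/IR_0$, the coordinate ring of $Y\cap Z$. Since $IR_0$ lies in the Jacobson radical, the map $\KSp_1(R_0)\to\KSp_1(B)$ is an isomorphism. Indeed, a symplectic basis over $B$ lifts to one over $R_0$ by the Gram--Schmidt process, and a symplectic matrix congruent to $1$ modulo the radical is elementary, by Gaussian elimination. By Lemma~\ref{lem:KSp}, $[u]$ lies in the image of a divisible group. As $[u]$ was arbitrary, $G$ is divisible.

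By Lemma~\ref{lem:rep} again, we can write $[u]=(n-1)!\,[w]$ with $w\in\Um_n(A_0)$. The self-map of $S$ that raises the first coordinate to the $j$-th power has degree $j$ in $GW(\C)=\Z$. Thus
\[
[u]=\bigl[\bigl(w_1^{(n-1)!},w_2,\dots,w_n\bigr)\bigr].
\]
A unimodular vector of this form is completable over any commutative ring, by Suslin's theorem \cite{Su77a}.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Put $n=\mu(I/I^2)$. By Lemma~\ref{lem:small} we may assume $n\ge3$.

In case (2) we may also assume $k=\C$. Indeed, $I$ and $n$ generators of $I/I^2$ are defined over a countable algebraically closed subfield $k_0$, which embeds in $\C$. If the corresponding ideal over $\C$ has $n$ generators, then the same holds over a finitely generated $k_0$-subalgebra of $\C$. Specializing at a $k_0$-point of that algebra gives $n$ generators over $k_0$, and hence over $k$.

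Choose $f\in A_0^n$ generating $IA_0$. By \eqref{eq:delta} and Proposition~\ref{prop:first}, there is $\sigma\in\SL_n(A_0)$ with $\delta[\sigma e_1]=-o(f)$. By \eqref{eq:change}, $o(\sigma f)=0$.

It remains to check that $H^{q+1}_\Phi(\pi_q)\cong H^q(X_0,\pi_q)$ vanishes for $q\ge n$. If $q>\dim Z$, this is Lemma~\ref{lem:cd}. The only other possibility is $q=n=\dim Z$ in case (2), and this is Proposition~\ref{prop:pin}. Proposition~\ref{prop:obs}, applied to $\sigma f$, now gives $\mu(I)\le n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
If $n\le2$, use Lemma~\ref{lem:small}. If $d\le2n$, then $\dim A/I=d-n\le n$, and Theorem~\ref{thm:B} applies. If $n\ge3$ and $d\ge2n+1$, extend the ideal of Theorem~\ref{thm:A} to a polynomial ring in $d$ variables. Its conormal module is still free of rank $n$. It still needs $n+1$ generators, as one sees by setting the new variables equal to zero.
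\end{proof}

The same arguments remove, in characteristic zero, the normality hypothesis from the main theorem of \cite{FRS}.

\begin{corollary}
Let $R$ be any finitely generated algebra of dimension $n\ge3$ over an algebraically closed field of characteristic zero. Then every stably free $R$-module of rank $n-1$ is free.
\end{corollary}

\begin{proof}
Stably free modules of rank $n$ are free \cite{Su77b}, so it suffices to show that every element of $\Um_n(R)$ is completable. As above, we may assume that the field is $\C$. Write $R=A/I$ and lift the given vector to $u\in\Um_n(A_0)$. By Proposition~\ref{prop:first}, $[u]=[\sigma e_1]$ for some $\sigma\in\SL_n(A_0)$. The remaining obstructions to a homotopy between $u$ and $\sigma e_1$ lie in the groups $H^q(X_0,\pi_q)$ with $q\ge n$, which vanish. So the two vectors are homotopic on some neighbourhood. By (M3) and (L), $u$ is completable.
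\end{proof}

Over algebraically closed fields of positive characteristic, our results decide Murthy's conjecture for every pair $(n,d)$ except $d=2n\ge6$, which we leave open.

\end{document}
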